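# Polynomial-time learning of latent tree distributions from conditional samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider probability distributions on strings whose unfoldings along a given tree have low rank. This class contains latent tree models and graphical models of small treewidth with hidden variables. We prove that such a distribution can be learned in total variation from samples of the next symbol conditioned on a chosen prefix, in time polynomial in the length, the alphabet size, the rank and the inverse accuracy. No nondegeneracy is assumed, the tree need not agree with the order of the symbols, and the low-rank condition may hold only approximately. This extends the theorem of Liu and Moitra from chains to arbitrary trees. The main step merges the approximations on two subtrees with a loss that does not depend on the rank.

*AMS:* 68Q32, 15A69, 62H22, 65F55.

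## 1 Introduction

A distribution of $n$ discrete variables is a tensor with exponentially many entries. Models with hidden variables describe it by few parameters. In a *hidden Markov model* the hidden variables form a chain. In a *latent tree model*, the standard model of phylogenetics, they form a tree. In both cases, if the hidden variables have $r$ states, then every edge splits the observed variables into two groups, and the matrix of their joint probabilities has rank at most $r$.

From independent samples these models can be learned efficiently in special cases, e.g. for two states [4] or for well-conditioned transition matrices [9, 13, 14]. In general the problem is as hard as learning parities with noise, even for a known chain [13].

The situation changes if the learner may choose a prefix of the string and sample its continuation. Kakade, Krishnamurthy, Mahajan and Zhang [10] learned low-rank chains from such *conditional samples*, in time depending on an additional fidelity parameter. Liu and Moitra [12] removed this parameter and obtained a polynomial algorithm for every chain of low rank. A related result for chains with approximately low-rank logits is given in [5].

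To our knowledge, no polynomial algorithm has been available for trees. The leaves can be reordered so that a tree of rank $r$ becomes a chain of rank $r^{O(\log n)}$, and in general no order avoids such growth [3]. Thus [12] gives only a quasipolynomial bound, and it needs an oracle for the new order. Working on the tree itself meets a similar obstacle. The approximations on two subtrees are multiplied, and so are their errors. The known estimates for this operation lose a factor that grows with the rank at each level of a balanced tree [15, 8].

We show that this loss can be avoided. Given the tree, we learn the distribution to accuracy $\varepsilon$ in time $\mathrm{poly}(n,q,r,1/\varepsilon)$, where $q$ is the alphabet size, using the same oracle as [12] (Thm. 2). As in [10, 12], conditional distributions are represented by bounded combinations of a few sampled ones, and errors are propagated along a balanced tree as in [15]. The new ingredient is a linear program that corrects the approximation on one subtree using *the errors actually made on the other*. After this correction each level costs only an absolute constant.

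Sec. 2 fixes the notation. In Sec. 3 we balance the tree and choose representative rows. Sec. 4 contains the merging step, and Sec. 5 explains how its data are estimated. In Sec. 6 we assemble the algorithm and prove the main theorem.

## 2 Notation, definitions and preliminaries

Let $\Sigma$ be an alphabet of size $q\ge2$, let $n\ge 2$, and put $[n]=\{1,\dots,n\}$. For vectors, matrices and tensors, $\|\cdot\|$ is the sum of the moduli of the entries. For distributions, $\|p-p'\|$ is twice the total variation distance. The marginal of $p$ on the first $t$ coordinates is $p_{[t]}$.

For $S\subset[n]$, the *unfolding* of $p$ is the matrix with rows indexed by $\Sigma^S$ and columns by $\Sigma^{[n]\setminus S}$. Its distance in $\|\cdot\|$ to the matrices of rank at most $r$ is denoted by $\operatorname{dist}_r(p,S)$. This quantity is 1-Lipschitz in $p$, is unchanged when $S$ is replaced by its complement, and does not increase when coordinates are summed out. Moving one coordinate from the rows to the columns multiplies a rank by at most $q$, so
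$$\operatorname{dist}_{qr}(p,S\setminus\{t\})\le \operatorname{dist}_r(p,S).\tag{1}$$

A *dimension tree* is a rooted binary tree whose leaves are the coordinates. The set of leaves below a node $u$ is $I_u$.

The *conditional oracle* takes a prefix $y\in\Sigma^{t-1}$ and returns an independent sample of the next symbol from $p(\cdot\,|\,y)$. For a prefix of probability zero it samples from an arbitrary fixed distribution. Replacing the conditionals one at a time shows that any two distributions satisfy
$$\|p-p'\|\le\sum_{t=1}^n \mathbb E_{y\sim p_{[t-1]}}\|p(\cdot\,|\,y)-p'(\cdot\,|\,y)\|.\tag{2}$$

We use the *maximum-volume principle* (see [6], or [1] under the name of barycentric spanners). From a compact family of vectors spanning a space of dimension $k$, choose $k$ vectors with the largest determinant in modulus. By Cramer's rule, every vector of the family is a combination of these with coefficients in $[-1,1]$.

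Applied to the unit ball of a $k$-dimensional subspace $V\subset\ell_1$, the principle gives an Auerbach basis: unit vectors $f_1,\dots,f_k$ such that
$$x=\sum_i c_if_i\quad\Longrightarrow\quad |c_i|\le\|x\|.\tag{3}$$
Extending the coordinate functionals by the Hahn–Banach theorem, we obtain a projection onto $V$ of norm at most $k$.

## 3 Balanced trees and maximum-volume dictionaries

By (2), it suffices to predict each symbol from the preceding ones. We first construct a shallow tree for each of these problems. The splitting is the classical one for arithmetic expressions [2].

**Lemma 1.** *Suppose that $\operatorname{dist}_r(P,I_u)\le\delta'$ for all nodes of a dimension tree $T$ on $[n]$. For each $t=2,\dots,n$ one can construct from $T$, in polynomial time, a dimension tree $T_t$ on $[t-1]$ of height at most $4\log_2n$ whose nodes satisfy*
$$\operatorname{dist}_{qr^2}(P_{[t]},I_u)\le(r+1)^2\delta'.$$

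*Proof.* Call a set a *block* if it has the form $I_u$ or $I_u\setminus I_w$, where $w$ is a descendant of $u$ in $T$. We claim that four levels of binary splitting divide a block of size $s\ge2$ into blocks of size at most $s/2$, with all intermediate sets being blocks. Empty sets are dropped.

For $I_u\setminus I_w$, let $u=u_0,\dots,u_k=w$ be the path from $u$ to $w$, and take the least $j$ with $|I_u\setminus I_{u_j}|>s/2$. Two splits give
$$I_u\setminus I_{u_{j-1}},\qquad I_{u_{j-1}}\setminus I_{u_j},\qquad I_{u_j}\setminus I_w .$$
The first and the last have size at most $s/2$, and the middle one is the leaf set of a node.

For a set $I_v$ with $s/2<|I_v|\le s$, take the lowest node $g$ in the subtree of $v$ with $|I_g|>s/2$. Two splits give $I_v\setminus I_g$ and the leaf sets of the two children of $g$. This proves the claim. Iterating it gives a tree of blocks of height at most $4\log_2n$.

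The complement of $I_u\setminus I_w$ is the disjoint union of $A=I_w$ and $B=[n]\setminus I_u$. Let $\Pi_A$ be a projection of norm at most $r$ onto the column space of a best rank-$r$ approximation of the unfolding for $A$, and define $\Pi_B$ likewise. We apply them to $P$ in the coordinates $A$ and $B$, respectively. Each moves $P$ by at most $(r+1)\delta'$, hence
$$\|P-\Pi_A\Pi_BP\|\le(r+1)\delta'+r(r+1)\delta'=(r+1)^2\delta'.$$
The unfolding of $\Pi_A\Pi_BP$ for $A\cup B$ has rank at most $r^2$.

It remains to sum out the coordinates after $t$, apply (1), intersect all blocks with $[t-1]$, and remove empty and repeated nodes. ∎

From here to the end of Sec. 5 we fix $t$, the tree $T_t$ and the distribution $Q=P_{[t]}$. We put $R=qr^2+1$ and assume that
$$\operatorname{dist}_{R-1}(Q,I_u)\le\delta\le1\quad\text{for all nodes }u.\tag{4}$$
At a node $u$ we write a string as $(y,z)$, where $y\in\Sigma^{I_u}$ and $z$ collects the other coordinates, including the $t$-th. The marginals of $y$ and $z$ are $\mu_u$ and $\nu_u$. The conditional distribution of $z$ given $y$ is $\pi_y$.

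The *dictionary* of $u$ consists of independent samples $y_1,\dots,y_m$ from $\mu_u$. The dictionaries of different nodes are independent. We put
$$\pi[c]=\sum_l c_l\pi_{y_l},\qquad \mathcal C=\Big\{c\in\mathbb R^m:\ \sum_l c_l=1,\ \|c\|\le R\Big\}.$$
An *encoder* is a map $c_u:\Sigma^{I_u}\to\mathcal C$. Its error is
$$\Delta_u=\mathbb E_{y\sim\mu_u}\|\pi[c_u(y)]-\pi_y\|.$$

Let $c_u^*(y)$ minimize $\|\pi[c]-\pi_y\|$ over $\mathcal C$, chosen by a rule that depends only on $Q$ and this dictionary. Denote the minimum by $\rho_u(y)$ and its mean over $y\sim\mu_u$ by $\rho_u$. The first coordinate vector $e_1$ lies in $\mathcal C$, so $\rho_u(y)\le2$. The encoder $c_u^*$ is used only in the analysis.

**Lemma 2.** *Averaging over the dictionary,*
$$\mathbb E\rho_u\le\frac{2R}{m+1}+(m+1)\delta.$$

*Proof.* Write the unfolding as $A+E$ with $\operatorname{rank}A\le R-1$ and $\|E\|\le\delta$. For $\mu_u(y)>0$ put
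$$\phi(y)=\big(A(y,\cdot)/\mu_u(y),\,1\big),\qquad e(y)=\|E(y,\cdot)\|/\mu_u(y).$$
The vectors $\phi(y)$ span a space of dimension at most $R$, and $\mathbb E\,e(y)\le\delta$.

Draw one more sample $y_0$ and take a maximum-volume subfamily of $\phi(y_0),\dots,\phi(y_m)$. It has at most $R$ members. Every other member is a combination of them with coefficients in $[-1,1]$.

By symmetry, with probability at least $1-R/(m+1)$ we therefore have $\phi(y_0)=\sum_{l\ge1}c_l\phi(y_l)$, with at most $R$ nonzero coefficients, all in $[-1,1]$. The last coordinate shows that $c\in\mathcal C$, and
$$\|\pi[c]-\pi_{y_0}\|\le\sum_{l=0}^m e(y_l).$$
In the remaining case we use $\rho_u(y_0)\le2$. ∎

## 4 Merging with a loss independent of the rank

Let $u$ have the left child $v$ and the right child $w$. We write $y=(a,b)$, and denote the dictionaries of $v$, $w$, $u$ by $(a_i)$, $(b_k)$, $(y_l)$. Define the *kernels*
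$$K(a,b,z)=\frac{Q(a,b,z)}{\mu_v(a)\mu_w(b)\nu_u(z)},\qquad K_u(y,z)=\frac{Q(y,z)}{\mu_u(y)\nu_u(z)},\qquad J_y=\frac{\mu_u(a,b)}{\mu_v(a)\mu_w(b)},$$
with $0/0=0$. Then $K=J_yK_u$.

In this section the dictionaries are fixed, and expectations refer to *independent* $a\sim\mu_v$, $b\sim\mu_w$, $z\sim\nu_u$. A coefficient vector in place of an argument means the linear combination over the dictionary, e.g.
$$K(\alpha,b,z)=\sum_i\alpha_iK(a_i,b,z),\qquad K(\alpha,\gamma,z)=\sum_{i,k}\alpha_i\gamma_kK(a_i,b_k,z).$$

Suppose that encoders $\alpha=c_v$ and $\beta=c_w$ are given, and put $\beta^*=c_w^*$. In terms of the kernel,
$$\Delta_v=\mathbb E|K(\alpha(a),b,z)-K(a,b,z)|,\qquad \Delta_w=\mathbb E|K(a,\beta(b),z)-K(a,b,z)|.$$
The same formula with $\beta^*$ gives $\rho_w$.

The obvious approximation of $K(a,b,z)$ is $K(\alpha(a),\beta(b),z)$. However, the left error is known to be small only on average over true strings $b$. The signed combination $\beta(b)$ may amplify it by a factor as large as $\|\beta(b)\|$. We measure this amplification and penalize it. Define three seminorms:
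$$\begin{aligned}
Y(\gamma)&=\mathbb E_{a,z}|K(a,\gamma,z)|,\\
W(\gamma)&=\mathbb E_{a,z}|K(\alpha(a),\gamma,z)-K(a,\gamma,z)|,\\
H(c,\Theta)&=\mathbb E_z\Big|K_u(c,z)-\sum_{i,k}\Theta_{ik}K(a_i,b_k,z)\Big|.
\end{aligned}$$
Note that $H(c,0)=\|\pi[c]\|$.

We assume that seminorms $\hat Y,\hat W,\hat H$ are available which satisfy, for all arguments,
$$|\hat Y(\gamma)-Y(\gamma)|\le\tau\|\gamma\|,\qquad |\hat W(\gamma)-W(\gamma)|\le\tau\|\gamma\|,\qquad |\hat H(c,\Theta)-H(c,\Theta)|\le\tau(\|c\|+\|\Theta\|).\tag{5}$$

The encoder of $u$ is computed in two steps. First we correct the right coefficients:
$$\gamma(b)\in\arg\min_{\|\gamma\|\le R}\ \hat Y(\gamma-\beta(b))+\hat W(\gamma).\tag{6}$$
Then we express the product through the dictionary of $u$:
$$(c',J)\in\arg\min\Big\{\hat H\big(c',\alpha(a)\otimes\gamma(b)\big):\ \sum_lc'_l=J,\ \ \|c'\|\le RJ,\ \ \hat H(c',0)\le4J\Big\}.\tag{7}$$
The pair $(0,0)$ is always feasible. We set $c_u(a,b)=c'/J$ if $J>0$, and $c_u(a,b)=e_1$ otherwise. In both cases $c'=Jc_u(a,b)$ and $c_u(a,b)\in\mathcal C$.

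The estimates involve one more quantity, the error of $\beta^*$ on the left dictionary:
$$\kappa_u=\sum_i\mathbb E_{b,z}|K(a_i,\beta^*(b),z)-K(a_i,b,z)|.$$

**Lemma 3.** *The error $\Phi=\mathbb E|K(\alpha(a),\gamma(b),z)-K(a,b,z)|$ satisfies*
$$\Phi\le\Delta_v+2\Delta_w+2\rho_w+R\kappa_u+6R\tau.$$

*Proof.* Inserting $K(a,\gamma(b),z)$ and $K(a,\beta(b),z)$, we obtain
$$\Phi\le\mathbb E_b\big[W(\gamma(b))+Y(\gamma(b)-\beta(b))\big]+\Delta_w .$$
On the feasible set of (6), the objective differs from its exact version by at most $3R\tau$. Since $\beta^*(b)$ is feasible, the expression in brackets is at most
$$W(\beta^*(b))+Y(\beta^*(b)-\beta(b))+6R\tau .$$
The mean of the second term is at most $\rho_w+\Delta_w$. For the first term, omit $z$ and write
$$K(\alpha,\beta^*)-K(a,\beta^*)=\big[K(\alpha,\beta^*)-K(\alpha,b)\big]+\big[K(\alpha,b)-K(a,b)\big]+\big[K(a,b)-K(a,\beta^*)\big].$$
Since $|\alpha_i(a)|\le R$, the mean moduli of the three differences are at most $R\kappa_u$, $\Delta_v$ and $\rho_w$. ∎

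**Theorem 1.** *For any encoders of the children, the encoder defined by (6) and (7) satisfies*
$$\Delta_u\le24\Delta_v+48\Delta_w+48\rho_w+24R\kappa_u+12\rho_u+192R^2\tau.\tag{8}$$

*Proof.* Every encoder has error at most $R+1$, so (8) is trivial if $R\tau>1/2$. Assume $R\tau\le1/2$.

Fix $y=(a,b)$ with $\mu_u(y)>0$. Let $(c',J)$ be the solution of (7), let $c=c_u(y)$, and put
$$\varphi_y=\mathbb E_z|K(\alpha(a),\gamma(b),z)-K(a,b,z)|,\qquad x=\|\pi[c']-J_y\pi_y\|.$$
Comparing total masses gives $|J-J_y|\le x$.

We have $\|\pi[c_u^*(y)]\|\le3$, so by (5) the pair $(J_yc_u^*(y),J_y)$ is feasible in (7). Its exact objective is at most $J_y\rho_u(y)+\varphi_y$. Using (5) twice, together with $\|\alpha\otimes\gamma\|\le R^2$, we find
$$x\le H(c',\alpha\otimes\gamma)+\varphi_y\le2\varphi_y+J_y\rho_u(y)+\tau R\,(J+J_y+2R).$$
Since $J\le J_y+x$ and $\tau R\le1/2$, it follows that
$$x\le4\varphi_y+2J_y\rho_u(y)+4\tau R\,(J_y+R).$$

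The last constraint in (7) and the estimate (5) give $\|\pi[c]\|\le5$. This also holds for $c=e_1$. Hence
$$J_y\|\pi[c]-\pi_y\|\le x+|J_y-J|\,\|\pi[c]\|\le6x.$$
Multiply by $\mu_v(a)\mu_w(b)$ and sum over $y$. Since $\mu_v(a)\mu_w(b)J_y=\mu_u(y)$, we obtain
$$\Delta_u\le24\Phi+12\rho_u+24\tau R(1+R).$$
Lemma 3 now gives (8). ∎

**Remark 1.** In (8) the rank multiplies only quantities that can be made small separately at each node. The inherited errors $\Delta_v$ and $\Delta_w$ have absolute coefficients. Their total amplification on $T_t$ is therefore at most $72^{4\log_2n}\le n^{25}$.

## 5 Estimation of kernels by scaling

We now construct seminorms satisfying (5). We assume that $Q$ can be sampled and evaluated exactly. We also assume that its values are integer multiples of $1/B$ for an integer $B$ with $\ln B\le L$, where $L\ge1$ is an integer.

The marginals in the denominators of the kernels are exponentially long sums, and the oracle does not provide them. We recover their effect by scaling a sampled array. This works because the kernels have light tails.

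**Lemma 4.** *For $\lambda\ge1$ put $M=(2R\lambda^2)^2$ and $\xi=4\delta+6/\lambda$. Under the product of the corresponding marginals,*
$$\mathbb E(K_u-M)_+\le\xi,\qquad \mathbb E(K-M)_+\le\xi.$$

*Proof.* Write the unfolding at $u$ as $A+E$, as in Lemma 2. By (3),
$$|A(y,z)|\le\ell(y)\,\omega(z),\qquad \ell(y)=\|A(y,\cdot)\|,\quad \omega=\sum_i|f_i|,$$
where $(f_i)$ is an Auerbach basis of the row space. Here $\|\ell\|\le2$ and $\|\omega\|\le R$.

The events $\ell(y)>\lambda\mu_u(y)$ and $\omega(z)>R\lambda\nu_u(z)$ have $Q$-probabilities at most $2/\lambda$ and $1/\lambda$. Outside them, $K_u>2R\lambda^2$ implies $Q\le2|E|$. Therefore
$$Q\{K_u>2R\lambda^2\}\le2\delta+3/\lambda.$$
Summing out $z$ in (4) for the node $v$, we see that the same argument applies to $\mu_u$ and its kernel $J_y$. Since $K=J_yK_u$, we obtain $Q\{K>M\}\le\xi$.

Finally, $\mathbb E(K-M)_+\le\mathbb E\,K\mathbf 1_{K>M}=Q\{K>M\}$, and likewise for $K_u$. ∎

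The next lemma uses the convex potential of matrix scaling [16]. Estimating unknown normalizing constants by equations of this kind goes back at least to [17].

**Lemma 5.** *Let $F$ be one of the kernels $K_u$, $K$, and let $N\ge1$ be an integer. Given a point drawn from the product of the marginals, one can compute, with $\mathrm{poly}(N,L,n)$ operations and accesses to $Q$, a rational number $\hat F$ such that*
$$\mathbb E|\hat F-F|\le G+\sqrt{2G}+\frac1N,\qquad G=3L\Big(2\xi+\frac M{\sqrt N}\Big)+\frac1N .$$

*Proof.* The point consists of $d\in\{2,3\}$ independent groups of coordinates. For each group, draw $N-1$ further samples from its marginal and insert the given value at a uniformly random position. We obtain independent samples $x_{ij}$, where $i\le d$ and $j\le N$.

A multi-index $\mathbf j\in[N]^d$ selects one sample from each group, and thus values $Q_{\mathbf j}$ and $F_{\mathbf j}$. The multi-index of the given point is uniform and independent of the array.

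Consider the convex function
$$\Psi(g)=\operatorname*{avg}_{\mathbf j}\ Q_{\mathbf j}\exp\Big(\sum_i g_{i,j_i}\Big)-\sum_i\operatorname*{avg}_j\ g_{ij},\qquad g\in[0,L]^{d\times N}.$$
Its values and Lipschitz constant are at most $e^{O(L)}\mathrm{poly}(N)$. The ellipsoid method [7] finds, in polynomial time, a point $\hat g$ of the box at which $\Psi$ is within $1/N$ of its minimum. We output $Q_{\mathbf j}\exp(\sum_i\hat g_{i,j_i})$ at the given multi-index, rounded with error at most $1/N$.

Let $g^*_{ij}$ be minus the logarithm of the marginal probability of $x_{ij}$. This point lies in the box. Put $\sigma_{\mathbf j}=\sum_i(\hat g-g^*)_{i,j_i}$, so that the output before rounding is $F_{\mathbf j}e^{\sigma_{\mathbf j}}$. Let $S_{ij}$ be the average of $F_{\mathbf j}$ over the slice $j_i=j$, and let $\psi(\sigma)=e^\sigma-1-\sigma$. Then
$$\frac1N\ge\Psi(\hat g)-\Psi(g^*)=\operatorname*{avg}_{\mathbf j}F_{\mathbf j}\,\psi(\sigma_{\mathbf j})+\sum_i\operatorname*{avg}_j\ (\hat g-g^*)_{ij}\,(S_{ij}-1).$$

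Given $x_{ij}$, the entries of the slice have mean one. For $d=2$ they are independent. For $d=3$ the slice is a union of $N$ cyclic diagonals, each with $N$ independent entries. Splitting $F$ into $\min(F,M)$ and $(F-M)_+$, we obtain in both cases
$$\mathbb E|S_{ij}-1|\le M/\sqrt N+2\xi .$$
Since $|\hat g-g^*|\le L$ entrywise, it follows that $\mathbb E\operatorname{avg}F\psi(\sigma)\le G$.

For every real $\sigma$ we have $|e^\sigma-1|\le\psi(\sigma)+\sqrt{2\psi(\sigma)}$. For $\sigma\ge0$ this follows from $\psi\ge\sigma^2/2$, and for $\sigma<0$ from $\psi\ge(1-e^\sigma)^2/2$. The Cauchy–Schwarz inequality and $\mathbb E\operatorname{avg}F=1$ finish the proof. ∎

Let the dictionaries have size $m_1$ at left children and at the root, and size $m_2\ge m_1$ at right children.

To construct $\hat Y,\hat W,\hat H$, draw $N$ fresh pairs $(a^j,z^j)$ from $\mu_v\otimes\nu_u$ and compute $\alpha(a^j)$. Replace the expectations defining $Y,W,H$ by averages over these pairs, and replace each kernel value by its estimate from Lemma 5. Each seminorm becomes the mean modulus of $N$ linear forms. We round the coefficients of these forms to a common dyadic grid and store them. Let $\tau_u$ be the least $\tau$ for which (5) holds.

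**Lemma 6.** *Suppose that $\xi$, $M/\sqrt N$, the error bound of Lemma 5 and the grid step are all at most $\theta$. Then*
$$\mathbb E\tau_u\le40\,R\,m_1m_2(m_1+1)\,\theta .$$

*Proof.* Let $\chi=(\chi_1,\dots,\chi_D)$ be integrable functions, $\omega_j$ independent samples, and $\epsilon_j$ independent random signs. Symmetrization and the contraction principle [11, Thm. 4.12] give
$$\mathbb E\sup_{\|c\|\le1}\Big|\frac1N\sum_j|c\cdot\chi(\omega_j)|-\mathbb E|c\cdot\chi|\Big|\le4\sum_{k=1}^D\mathbb E\Big|\frac1N\sum_j\epsilon_j\chi_k(\omega_j)\Big|.\tag{9}$$
We apply (9) to each seminorm, conditionally on the dictionaries and on $\alpha$, and then average over these.

Altogether there are at most $3m_2+m_1m_2\le4m_1m_2$ functions $\chi_k$. Each is a combination of at most $m_1+1$ kernel values, with coefficients of modulus at most $R$. Unconditionally, each kernel value is taken at a point distributed as the product of the marginals.

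Truncating the kernels at $M$, we see that one function contributes at most $4R(m_1+1)(M/\sqrt N+\xi)$ to (9). Estimation and rounding add at most $R(m_1+1)\theta+\theta$. The total for one function is at most $10R(m_1+1)\theta$. ∎

## 6 Learning algorithm for trees

To obtain exact evaluations from the conditional oracle, we replace $p$ by a nearby random distribution $P$, as in [12]. For every prefix $y$, let $P(\cdot\,|\,y)$ be the empirical distribution of $N_0$ oracle answers. These answers are requested the first time $y$ is needed and are then stored.

We may regard all the answers as drawn in advance. Then $P$ is a fixed distribution, independent of the other random choices of the algorithm. Each $P_{[t]}$ can be sampled and evaluated exactly with at most $nN_0$ queries, and its values are multiples of $N_0^{-n}$. By (2),
$$\mathbb E\|P-p\|\le n\sqrt{q/N_0}.\tag{10}$$

---

**Algorithm 1.** Learning a distribution of low rank on a tree

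**Require:** a dimension tree $T$, the rank $r$, the accuracy $\varepsilon$, and a conditional oracle for $p$.

**Ensure:** the conditionals $\hat p(\cdot\,|\,y)$ for all prefixes $y$.

1. Store $\hat p_{[1]}=P_{[1]}$. For $t=2,\dots,n$, perform steps 2–5 with $Q=P_{[t]}$.
2. Construct $T_t$ by Lemma 1 and draw all its dictionaries.
3. At a leaf, set $c_u(y)=e_l$ for the first $l$ with $y_l=y$, and $c_u(y)=e_1$ if there is none.
4. At the internal nodes, from the bottom up, store $\hat Y,\hat W,\hat H$ and define $c_u$ by (6) and (7).
5. At the root, store the vectors $\pi_{y_l}=P(\cdot\,|\,y_l)\in\mathbb R^\Sigma$. Define $\hat p(\cdot\,|\,y)$ as the normalized positive part of $\pi[c_{\rm root}(y)]$.

---

Once the tables are stored, an encoder is evaluated by solving two linear programs at each internal node. The oracle is no longer needed.

**Theorem 2.** *There is an absolute constant $C$ with the following property. Let $0<\varepsilon<1$, and let $p$ be a distribution on $\Sigma^n$ such that*
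$$\operatorname{dist}_r(p,I_u)\le\Big(\frac{\varepsilon}{nqr}\Big)^C$$
*for all nodes of a given dimension tree. Then Alg. 1 uses $\mathrm{poly}(n,q,r,1/\varepsilon)$ oracle queries and bit operations, and returns a distribution $\hat p$ with*
$$\mathbb E\|\hat p-p\|\le\varepsilon .$$
*Without the oracle, $\hat p$ can be evaluated in polynomial time and sampled in expected polynomial time.*

*Proof.* **Parameters.** Put $R=qr^2+1$ and
$$\eta=\frac{\varepsilon}{18n^{26}},\qquad m_1=\Big\lceil\frac R\eta\Big\rceil,\qquad m_2=\Big\lceil\frac{R^2m_1}\eta\Big\rceil,\qquad\theta=\frac{\eta}{40R^3m_1m_2(m_1+1)}.$$
These do not depend on $C$, and $1/\theta$ is polynomial in $nqr/\varepsilon$. Next put
$$\delta_0=\Big(\frac\varepsilon{nqr}\Big)^C,\qquad N_0=\Big\lceil q\Big(\frac{8n}{\varepsilon\delta_0}\Big)^2\Big\rceil,\qquad L=\lceil n\ln N_0\rceil,\qquad\delta=2(r+1)^2\delta_0 .$$
Since $L=O(Cn\log(nqr/\varepsilon))$, we can fix $C$ so that $\delta\le\theta^2/(10^4L)$.

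Finally, take $\lambda=\lceil10^4L/\theta^2\rceil$, define $M$ and $\xi$ by Lemma 4, and put $N=(M\lambda)^2$. Then $\xi\le\theta^2/(10^3L)$, $M/\sqrt N=1/\lambda$ and $G\le\theta^2/100$. With a grid step between $\theta/2$ and $\theta$, the numerical assumptions of Lemma 6 hold.

**Accuracy.** By (10) and Markov's inequality, $\|P-p\|\le\delta_0$ except with probability $\varepsilon/8$. Fix such a $P$. By Lemma 1, condition (4) holds for every $t$.

Lemmas 2 and 6 give $\mathbb E\rho_u\le3\eta$ at every node and $R^2\,\mathbb E\tau_u\le\eta$ at every internal node. At a right child, Lemma 2 gives the stronger bound $\mathbb E\rho_w\le3\eta/(Rm_1)$. The left dictionary is independent of $\beta^*$, so
$$R\,\mathbb E\kappa_u=Rm_1\,\mathbb E\rho_w\le3\eta .$$
Theorem 1 therefore yields
$$\mathbb E\Delta_u\le72\max(\mathbb E\Delta_v,\mathbb E\Delta_w)+444\eta .$$

At a leaf with a dictionary of size $m$, only symbols missing from the dictionary cause an error. Thus
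$$\mathbb E\Delta_u\le2\sum_y\mu_u(y)(1-\mu_u(y))^m\le\frac{2q}{m+1}\le2\eta.$$
By induction, $\mathbb E\Delta_u+7\eta\le9\cdot72^h\eta$ at a node of height $h$. Hence $\mathbb E\Delta_{\rm root}\le9n^{25}\eta$.

The vector $f=\pi[c_{\rm root}(y)]$ has sum one, so $\|f_+\|=1+\|f_-\|$, where $f_\pm$ are its positive and negative parts. It follows that
$$\big\|f_+/\|f_+\|-\pi_y\big\|\le\|f_-\|+\|f_+-\pi_y\|=\|f-\pi_y\|.$$
Now (2) gives $\mathbb E\|\hat p-P\|\le9n^{26}\eta=\varepsilon/2$. Including the exceptional event, we obtain
$$\mathbb E\|\hat p-p\|\le\varepsilon/2+\delta_0+2\cdot\varepsilon/8\le\varepsilon.$$

**Complexity.** All sample sizes are polynomial. All stored coefficients have polynomial bit length, because they are rounded and bounded by $e^{O(L)}$ times a polynomial.

Write (6) and (7) as linear programs in standard form, and solve them by a deterministic polynomial algorithm that returns a basic optimal solution [7]. Their matrices are fixed. The inputs $\beta(b)$ and $\alpha(a)\otimes\gamma(b)$ enter only the right-hand sides, and do so linearly.

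Measure a rational vector by the largest bit length of its numerators and their common denominator. By Cramer's rule, the length of $c_u(a,b)$ is at most the sum of the lengths of $\alpha(a)$ and $\beta(b)$, plus a fixed polynomial. Summing over the tree, we see that all lengths remain polynomial.

Each encoder is therefore evaluated in polynomial time, and training needs polynomially many evaluations. The conditionals of $\hat p$ are explicit rational vectors, which gives the evaluator and the sampler. ∎

By Markov's inequality, running the algorithm with accuracy $\varepsilon\varepsilon'$ gives error at most $\varepsilon$ with probability at least $1-\varepsilon'$, provided that the hypothesis holds for that accuracy. It holds for every accuracy when the ranks are exactly at most $r$.

**Corollary 1.** *The following distributions are learnable from the conditional oracle, for any fixed order of the $n$ observed variables.*

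1. *Latent tree models on a given tree, with at most $k$ values per variable and arbitrary transition matrices, in time $\mathrm{poly}(n,k,1/\varepsilon)$.*
2. *Observed marginals of Markov random fields with at most $k$ values per variable, given a tree decomposition with bags of size at most $d$, in time $\mathrm{poly}(n,k^d,1/\varepsilon)$.*
3. *Distributions $|\phi(x)|^2$, where $\phi$ is a normalized tensor of rank at most $k$ at all nodes of a given dimension tree, in time $\mathrm{poly}(n,q,k,1/\varepsilon)$.*

*The time needed to process the given tree or decomposition is polynomial in its size and is added to these bounds.*

*Proof.* For part 2, make the decomposition binary by duplicating bags. Attach each observed variable as a leaf to a bag containing it, and prune the other leaves. Given the variables in the bag at one end of an edge, the two sides of the edge are independent. The unfolding is therefore a sum of at most $k^d$ matrices of rank one.

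Part 1 is the case $d=2$. For part 3, the entrywise product of two matrices of rank at most $k$ has rank at most $k^2$. ∎

**Remark 2.** If the sets $I_u$ of the internal nodes are the prefixes $[t]$, Thm. 2 gives the polynomial learnability proved in [12], by a different algorithm. Part 2 of the corollary remains polynomial for binary variables and treewidth $O(\log n)$.

## 7 Conclusions and future work

We have shown that conditional samples suffice to learn, in polynomial time, every distribution whose unfoldings along a given tree have low rank. Singular transition matrices and rare hidden states are allowed, as is an inverse-polynomial violation of the rank condition. The oracle may reveal the symbols in an order unrelated to the tree.

The proof uses maximum volume to bound the coefficients, and the correction (6) to keep the inherited errors from being multiplied by the rank. Since the loss per level is constant, a tree of logarithmic height gives a polynomial bound.

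Three limitations remain. The tree is part of the input, and we do not know whether it can be found efficiently from the same oracle. The output is a sampler and evaluator built from linear programs, and is not itself a latent tree model. Finally, the exponents are large and we have not optimized them, so a practical version of the algorithm would need further work.

## References

1. B. Awerbuch and R. Kleinberg, Online linear optimization and adaptive routing, *J. Comput. System Sci.* 74 (2008).
2. R. P. Brent, The parallel evaluation of general arithmetic expressions, *J. ACM* 21 (1974).
3. W. Buczyńska, J. Buczyński and M. Michałek, The Hackbusch conjecture on tensor formats, *J. Math. Pures Appl.* 104 (2015).
4. M. Cryan, L. A. Goldberg and P. W. Goldberg, Evolutionary trees can be learned in polynomial time in the two-state general Markov model, *SIAM J. Comput.* 31 (2001).
5. N. Golowich, A. Liu and A. Shetty, Provably learning from modern language models via low logit rank, preprint (2025).
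6. S. A. Goreinov and E. E. Tyrtyshnikov, The maximal-volume concept in approximation by low-rank matrices, *Contemp. Math.* 280 (2001).
7. M. Grötschel, L. Lovász and A. Schrijver, *Geometric Algorithms and Combinatorial Optimization*, Springer, 1988.
8. J. Guth Jarkovský, A. Molnár, N. Schuch and J. I. Cirac, Efficient description of many-body systems with matrix product density operators, *PRX Quantum* 1 (2020).
9. D. Hsu, S. M. Kakade and T. Zhang, A spectral algorithm for learning hidden Markov models, *J. Comput. System Sci.* 78 (2012).
10. S. M. Kakade, A. Krishnamurthy, G. Mahajan and C. Zhang, Learning hidden Markov models using conditional samples, *Proc. COLT* (2023).
11. M. Ledoux and M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.
12. A. Liu and A. Moitra, Model stealing for any low-rank language model, *Proc. STOC* (2025).
13. E. Mossel and S. Roch, Learning nonsingular phylogenies and hidden Markov models, *Ann. Appl. Probab.* 16 (2006).
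14. A. P. Parikh, L. Song and E. P. Xing, A spectral algorithm for latent tree graphical models, *Proc. ICML* (2011).
15. D. V. Savostyanov, Quasioptimality of maximum-volume cross interpolation of tensors, *Linear Algebra Appl.* 458 (2014).
16. R. Sinkhorn, A relationship between arbitrary positive matrices and doubly stochastic matrices, *Ann. Math. Statist.* 35 (1964).
17. Y. Vardi, Empirical distributions in selection bias models, *Ann. Statist.* 13 (1985).
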